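\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}{\hat\sigma}
\newcommand{\hp}{\hat\phi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Anomalous dissipation for the Boussinesq equations]{On anomalous dissipation for the Boussinesq equations with a smooth heat source}
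\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Boussinesq equations on $\T^3$ with no body force. We construct a heat source in $C^\infty(\T^3\times[0,1])$ for which the inviscid solution starting from rest is smooth for $t<1$ and loses all but an arbitrarily small fraction of its kinetic energy at $t=1$. For the viscous equations we construct heat sources, converging in $C^\infty$ as the viscosity vanishes, for which the smooth solutions starting from rest dissipate all but an arbitrarily small fraction of the work done by buoyancy.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Boussinesq system
\begin{equation}\label{B}
\begin{cases}
u_t+\dv(u\otimes u)+\nabla p=\nu\Delta u+\theta e_3,\\
\dv u=0,\\
\theta_t+\dv(u\theta)=\kappa\Delta\theta+h,
\end{cases}
\qquad\text{in }\T^3\times[0,1],
\end{equation}
where $\T=\R/2\pi\mathbb Z$. The unknowns are the velocity $u$, the pressure $p$ and the temperature $\theta$. The constants $\nu,\kappa\ge0$ are the viscosity and the thermal diffusivity. The only external input is the heat source $h$. Throughout, integrals and $L^p$ norms over a torus are taken with respect to normalized measure. A smooth solution that starts from rest satisfies
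\begin{equation}\label{energy}
\frac12\|u(t)\|_2^2+\nu\int_0^t\|\nabla u\|_2^2\,dt'=\int_0^t\!\int_{\T^3}\theta u_3\,dx\,dt'.
\end{equation}
The right side is the work of buoyancy, through which heat produces mechanical energy. The zeroth law of turbulence predicts that the dissipation on the left can stay positive as $\nu\to0$, even when the input is smooth. Onsager \cite{On} proposed that such a limit is a singular ideal flow which fails to conserve energy.

For the Euler equations, energy is conserved above the H\"older exponent $1/3$ \cite{CET}. Non-conservative solutions below it were obtained in \cite{Is,BDSV}, by the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. For \eqref{B} with $\nu=\kappa=0$, Tao and Zhang \cite{TZ} constructed continuous solutions with prescribed kinetic energy, with and without a heat source. The exponent $1/3$ was reached by Miao, Nie and Ye \cite{MNY}, and in two dimensions by Koley \cite{Ko}. These constructions do not produce their solutions as limits of smooth viscous flows.

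For the Navier--Stokes equations, Bru\`e and De Lellis \cite{BD} proved anomalous dissipation in finite time with viscosity-dependent body forces bounded in $C^s$ for every $s<1$. Related results are in \cite{BCCDS,Ch,JS}. See \cite{DEIJ,AV,BSW} for passive scalars and \cite{BBT} for a hydrostatic model with a boundary. As observed in \cite{BD}, a finite-time example with uniformly smooth data and forcing requires a singularity of the inviscid equations.

Such singularities are now known. C\'ordoba and Mart\'inez-Zoroa \cite{CM} introduced a cascade of layers which gives blow-up for the porous media equation with a spatially smooth source; see also \cite{ABC}. For the planar Boussinesq system, blow-up with H\"older forcing was proved in \cite{CLM}. Alp\"oge and Buckmaster \cite{AB} obtained it with smooth forcing in both equations. For the unforced Euler equations see \cite{Zh}, an exposition of a manuscript of OpenAI. These results concern the growth of derivatives and do not assert a loss of energy.

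We show that smooth heating alone can produce both the inviscid anomaly and anomalous viscous dissipation.

\begin{theorem}\label{t1}
For every $\delta\in(0,1)$ there is $h\in C^\infty(\T^3\times[0,1])$ with the following property. The solution of \eqref{B} with $\nu=\kappa=0$ and $u(0)=0$, $\theta(0)=0$ is smooth and bounded on $\T^3\times[0,1)$, and
\[
E:=\lim_{t\uparrow1}\frac12\|u(t)\|_2^2=\int_0^1\!\int_{\T^3}\theta u_3\,dx\,dt>0 .
\]
As $t\uparrow1$, $u(t)$ converges weakly in $L^2$ to a field $u(1)$ with
\[
\frac12\|u(1)\|_2^2\le\delta E .
\]
\end{theorem}

\begin{theorem}\label{t2}
Let $\delta$, $h$ and $E$ be as in Theorem \ref{t1}. Let $0\le\kappa(\nu)\le C\nu^c$ for some $C,c>0$. For all small $\nu>0$ there are heat sources $h^\nu$, with
\[
h^\nu\to h\quad\text{in }C^\infty(\T^3\times[0,1])\quad\text{as }\nu\to0,
\]
such that \eqref{B} has a smooth solution $(u^\nu,\theta^\nu)$ on $[0,1]$ with zero initial data. These solutions are uniformly bounded, and
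\[
\lim_{\nu\to0}\int_0^1\!\int_{\T^3}\theta^\nu u_3^\nu\,dx\,dt=E,
\qquad
\liminf_{\nu\to0}\ \nu\int_0^1\|\nabla u^\nu\|_2^2\,dt\ge(1-\delta)E .
\]
\end{theorem}

Every fixed Prandtl number $\nu/\kappa\in(0,\infty]$ is allowed, and the limit is taken along all $\nu\to0$. Both theorems come from a planar flow, which has the following property.

\begin{theorem}\label{t3}
For every $\delta\in(0,1)$ there is $h\in C^\infty(\T^2\times[0,1])$ with the following property. The solution $(v,\theta)$ of the planar inviscid Boussinesq system with source $h$ and zero initial data is smooth for $t<1$ and belongs to $C([0,1];C^s)$ for every $s<1$. Moreover there is a nonzero $\rho_0\in C^\infty(\T^2)$ such that the solutions of $\rho_t+v\cdot\nabla\rho=\kappa\Delta\rho$, $\rho(0)=\rho_0$, satisfy
\[
\limsup_{\kappa\to0}\ \lim_{t\uparrow1}\|\rho(t)\|_2\le\delta\|\rho_0\|_2 .
\]
\end{theorem}

\begin{remark}
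As in \cite{BD}, the input in Theorem \ref{t2} depends on $\nu$, and the dissipation concentrates at one instant. We do not obtain a single source for all $\nu$, nor uniform H\"older bounds for $u^\nu$. The anomaly is in the kinetic energy; the temperature stays almost Lipschitz.
\end{remark}

We now describe the ideas of the proof. As in \cite{JY,BD}, one horizontal component of $u$ is a passive scalar carried by a planar flow. As in \cite{DEIJ}, the scalar is mixed by shears in alternating directions. The planar flow is built in generations. We borrow from \cite{CM,CLM,ABC,AB} the principle that each generation amplifies a tiny oscillatory seed, whose non-oscillatory errors are smooth and may be left in the source. The shears are exact plane waves on affine flows, in the sense of \cite{CC}. The use of the temperature as the only control also appears in \cite{NR}.

Three further points are needed.

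First, to mix a set of almost full measure, each shear must be \emph{removed} after use. Linear wave dynamics preserves area in phase space, so damping a wave by a large factor amplifies the errors at its edge by the same factor. We avoid this by damping in many small stages on nested sets. Each stage uses a global control with large intermediate amplification and trivial net effect, which turns a tiny local heating into a local change of order one.

Second, a wave can be created and removed so that the velocity and the temperature are restored while the fluid particles are not. This is what stirs the scalar.

Third, no error may be left in the momentum equation. We convert such errors into temperature by horizontal integration. The resulting nonlocal terms are cancelled exactly by the Reynolds stress of small auxiliary oscillations, in the spirit of \cite{DS}.

\section{Proof of the main results and plan of the paper}

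In the plane, $x_2$ is the vertical coordinate, $a^\perp=(-a_2,a_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$.

\begin{definition}
A \emph{planar flow} is a pair $(\psi,\theta)$ of smooth functions on $\T^2\times[0,1]$, with $\psi$ odd and $\theta$ even in $x_1$, such that
\begin{equation}\label{vort}
\partial_t\Delta\psi+\{\psi,\Delta\psi\}=\partial_1\theta .
\end{equation}
Its velocity is $v=\nabla^\perp\psi$, and its heat source is $h=\partial_t\theta+\{\psi,\theta\}$.
\end{definition}

If we subtract from $\theta$ and $h$ their spatial means, then $v_t+v\cdot\nabla v-\theta e_2$ has zero curl and zero mean. We thus obtain a solution of the planar Boussinesq system with no body force. This subtraction will be understood in the proofs of the theorems.

Given a large number $\lambda_{-1}$, define
\[
N_q=\exp(\log^2\lambda_{q-1}),\qquad \lambda_q=\exp(\log^2N_q),\qquad q\ge0 .
\]
Each term of $\lambda_{-1},N_0,\lambda_0,N_1,\dots$ eventually exceeds any fixed power of the previous one.

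Let $(a_q)$ be one of these sequences, and let $f_q$ be smooth functions, finitely many for each $q$. We write
\begin{itemize}
\item $f_q\in\cP(a_q)$ if for each $k$ there is $C_k$ with $\|f_q\|_{C^k}\le a_q^{C_k}$ for all $q$;
\item $f_q\in\cN(a_q)$ if $a_q^n\|f_q\|_{C^k}\to0$ as $q\to\infty$, for all $k$ and $n$.
\end{itemize}
The norms include time derivatives. These notions impose no condition on any single $q$. Note that $\cP(a_q)\cdot\cN(a_q)\subset\cN(a_q)$.

\begin{proposition}\label{main}
Let $\delta_1>0$, and let $\lambda_{-1}$ be sufficiently large. There are times $\frac12<t_0<t_1<\cdots\uparrow1$ and planar flows $(\psi_q,\theta_q)$, with velocities $v_q$ and sources $h_q$, such that the following hold.

\smallskip
\noindent{\rm(a)} The flow $(\psi_0,\theta_0)$ vanishes for $t\le t_0$, and $(\psi_{q+1},\theta_{q+1})=(\psi_q,\theta_q)$ for $t\le t_q$.

\smallskip
\noindent{\rm(b)} We have $\psi_q,\theta_q\in\cP(\lambda_q)$ and $h_{q+1}-h_q\in\cN(\lambda_q)$. For every $s<1$, $(v_q,\theta_q)$ converges in $C([0,1];C^s)$ to a limit $(v,\theta)$.

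\smallskip
\noindent{\rm(c)} Let $M=\lceil\lambda_2\rceil$, and let $\Phi$, with values in $\T$, be transported by $v$ with $\Phi(x,t_0)=Mx_2$. There are a continuous curve $\xi:[t_0,1)\to\R^2$ and a function $\Gamma:\T^2\times[0,1)\to[0,1]$ with these properties. The function $\Gamma$ equals $1$ for $t<t_0$. It is smooth and transported by $v$, except for jumps at times $t_0=s_1<s_2<\cdots\uparrow1$. For $t>t_0$ it vanishes near $\{x_1=0\}\cup\{x_1=\pi\}$, and
\begin{gather}
\sum_i\|\Gamma(s_i^+)-\Gamma(s_i^-)\|_2\le\delta_1,\qquad |\nabla\Gamma|\le\delta_1|\xi|,\label{c1}\\
\nabla\Phi=(\pm\xi_1,\xi_2)\quad\text{on }\{\Gamma>0,\ 0<\pm x_1<\pi\},\label{c2}\\
|\xi|\ge\lambda_{q+2}^{1/2}\ \text{ on }[t_q,t_{q+1}],\qquad \int_{t_q}^{t_{q+1}}|\xi|^2\,dt\ge\lambda_{q+3}.\label{c3}
\end{gather}
\end{proposition}

By (a) and (b), $h_q$ converges in $C^\infty(\T^2\times[0,1])$, and $(v,\theta)$ is smooth for $t<1$. Part (c) has the following consequences.

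\begin{lemma}\label{mix}
{\rm(i)} As $t\uparrow1$, $\sin\Phi(t)$ converges weakly to a function of $L^2$ norm at most $2\delta_1$.

\noindent{\rm(ii)} If $\rho_t+v\cdot\nabla\rho=\nu\Delta\rho$ and $\rho(t_0)=\sin Mx_2$, then $\|\rho(t_{q+1})\|_2\le4\delta_1+e^{-\nu\lambda_{q+3}}$.
\end{lemma}

\begin{proof}
(i) The weak limit exists because $v$ is bounded. By \eqref{c1}, $\|1-\Gamma(t)\|_2\le\delta_1$. Let $g$ be smooth. We integrate $\Gamma g\sin\Phi$ by parts using \eqref{c2}, and obtain
\[
\Big|\int g\sin\Phi\,dx\Big|\le\delta_1\|g\|_2+\delta_1\|g\|_1+|\xi(t)|^{-1}\|\nabla g\|_1 .
\]
The last term tends to zero by \eqref{c3}.

(ii) Put $a(t)=\exp(-\nu\int_{t_0}^t|\xi|^2)$ and $g=\rho-a\Gamma\sin\Phi$. Between jumps,
\[
g_t+v\cdot\nabla g-\nu\Delta g=\nu a\big[\dv(\sin\Phi\,\nabla\Gamma)+\cos\Phi\,\nabla\Gamma\cdot\nabla\Phi\big].
\]
Hence
\[
\frac d{dt}\|g\|_2^2\le\frac12\nu a^2\delta_1^2|\xi|^2+2\nu a\delta_1|\xi|^2\|g\|_2 ,
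\]
which gives $\frac d{dt}(\|g\|_2^2+\delta_1^2)^{1/2}\le-2\delta_1\dot a$. The jumps add at most $\delta_1$ in total, so $\|g\|_2\le4\delta_1$. Now use \eqref{c3}.
\end{proof}

We apply Proposition \ref{main} with $\delta_1=\delta/10$.

\begin{proof}[Proof of Theorem \ref{t1}]
We first generate a shear flow by heating. This step is carried out for all $\nu,\kappa\ge0$. Take $P\in C_c^\infty(0,\frac12)$, and let $a_\nu$ solve
\[
\dot a_\nu+\nu M^2a_\nu=\tfrac12M^2P^2,\qquad a_\nu(0)=0 .
\]
For $t\le t_0$ set $u=(0,-\partial_3\tilde\psi,\partial_2\tilde\psi)$, where
\[
\tilde\psi=M^{-1}a_\nu(t)\cos Mx_3+P(t)\big(\cos x_2-\cos(x_2+Mx_3)\big).
\]
The $x_2$-mean of $u_2$ is $a_\nu\sin Mx_3$, and that of $\partial_3(u_2u_3)$ is $-\frac12M^2P^2\sin Mx_3$. Therefore
\[
(\partial_t+u\cdot\nabla-\nu\Delta)\Delta\tilde\psi
\]
has zero $x_2$-mean. Let $\theta$ be its $x_2$-primitive with zero $x_2$-mean, and define $h$ by \eqref{B}. Both vanish outside $\supp P$ and depend smoothly on $\nu$ and $\kappa$. Near $t_0$ we have $u=(0,a_\nu(t)\sin Mx_3,0)$ and $\theta=0$. The number $a=a_0(t_0)$ can be made as large as we wish.

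Now take $\nu=\kappa=0$. For $t\ge t_0$ set
\[
u=(v_1,\ a\sin\Phi,\ v_2),
\]
where $v,\Phi,\theta,h$ are evaluated at $(x_1,x_3)$ and $v_1,v_2$ are the components of $v$. This solves \eqref{B} with a source in $C^\infty(\T^3\times[0,1])$. We have $E=\frac14a^2+\frac12\|v(1)\|_2^2$, and \eqref{energy} identifies $E$ with the work of buoyancy. Choose $a$ so large that $\|v(1)\|_2^2\le\delta E$. By Lemma \ref{mix}(i),
\[
\tfrac12\|u(1)\|_2^2\le\tfrac12\delta E+2\delta_1^2a^2\le\delta E.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
On $[0,t_0]$ we use the flow just constructed. Define $q=q(\nu)$ by
\begin{equation}\label{qnu}
\lambda_{q+3}^{-1/2}\le\nu<\lambda_{q+2}^{-1/2}.
\end{equation}
For $t\ge t_0$ take the planar velocity $v_{q+1}$ and the temperature
\[
\theta^\nu=\theta_{q+1}-\nu\int_0^{x_1}\Delta^2\psi_{q+1}\,dx_1 .
\]
The integral is periodic because $\psi_{q+1}$ is odd. The viscous vorticity equation holds exactly, and the required source is
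\[
h^\nu=h_{q+1}-\nu(\partial_t+v_{q+1}\cdot\nabla)\int_0^{x_1}\Delta^2\psi_{q+1}\,dx_1-\kappa\Delta\theta^\nu .
\]
By (b) and \eqref{qnu}, the last two terms tend to zero in $C^\infty$. Thus $h^\nu\to h$ in $C^\infty$.

The remaining component of $u^\nu$ is $a_\nu(t_0)\rho$, where $\rho_t+v_{q+1}\cdot\nabla\rho=\nu\Delta\rho$ and $\rho(t_0)=\sin Mx_3$. It is smooth, and bounded by the maximum principle. The work of buoyancy converges to $E$, because $\theta^\nu$ and $u^\nu_3$ converge uniformly.

Since $v_{q+1}=v$ up to time $t_{q+1}$, Lemma \ref{mix}(ii) and \eqref{qnu} give $\limsup\|\rho(1)\|_2\le4\delta_1$. Hence
\[
\limsup_{\nu\to0}\tfrac12\|u^\nu(1)\|_2^2\le\tfrac12\delta E+8\delta_1^2a^2\le\delta E ,
\]
and \eqref{energy} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Take the limit flow of Proposition \ref{main} and $\rho_0=\sin Mx_2$. Apply Lemma \ref{mix}(ii) with $\kappa$ in place of $\nu$, and let $q\to\infty$ along \eqref{qnu}.
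\end{proof}

\subsection{Outline of the proof of the proposition}
At time $t_q$ the flow $(\psi_q,\theta_q)$ is affine on many small cells, with vertical temperature gradient close to $N_q^2$. Inside these cells we create and remove a large number of plane waves of frequency $\lambda_{q+1}$. Each of them doubles the gradient of the scalar. A final wave is not removed. It is turned to the horizontal and supplies the stratification $N_{q+1}^2$ for the next generation.

Section \ref{s3} collects some identities. Section \ref{s4} constructs the ordinary differential equations which describe the flow in the cells, for all generations at once. Section \ref{s5} realizes the required small controls without a body force. Section \ref{s6} localizes the waves. Section \ref{s7} completes the induction. From now on, $C$ denotes constants independent of $q$ and $\lambda_{-1}$, and $\lambda_{-1}$ is assumed large.

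\section{Preliminaries}\label{s3}

\subsection{Affine flows and plane waves}

\begin{definition}
An \emph{affine state} $(G,b)$ consists of a smooth curve $G(t)\in SL_2(\R)$ and a constant vector $b$, such that $A=\dot GG^{-1}$ and $B=G^{-T}b$ satisfy
\begin{equation}\label{aff}
\frac d{dt}(A_{21}-A_{12})=B_1 .
\end{equation}
\end{definition}

For any curve $X(t)$, the fields $v=\dot X+A(x-X)$ and $\theta=B\cdot(x-X)$ then solve \eqref{vort} with zero heat source. We always work in the coordinates $x-X(t)$, which we again call $x$, and we write
\[
D=\partial_t+Ax\cdot\nabla .
\]
Suppose the background has this velocity and a temperature $\theta^b$, and solves \eqref{vort}. Adding a perturbation $(\psi,\theta)$ preserves \eqref{vort} if and only if
\begin{equation}\label{pert}
D\Delta\psi+\{\psi,\Delta\psi\}=\partial_1\theta .
\end{equation}
The perturbation changes the heat source by
\begin{equation}\label{heat}
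D\theta+\{\psi,\theta^b+\theta\}.
\end{equation}

Given a constant vector $m\ne0$, put $k=G^{-T}m$ and $c=b\cdot m^\perp$. Then $D(k\cdot x)=0$, $k^\perp=Gm^\perp$ and $c=B\cdot k^\perp$. Suppose that
\begin{equation}\label{wave}
\frac d{dt}(|k|^2\alpha)=k_1\beta,\qquad \dot\beta=-c\,\alpha .
\end{equation}
For any profile $P$, the plane wave
\[
\psi=\alpha P(k\cdot x),\qquad \theta=\beta P'(k\cdot x)
\]
solves \eqref{pert} and makes \eqref{heat} vanish, because the bracket of two functions of $k\cdot x$ is zero. Where $P''=1$, the total flow is affine again. Its velocity gradient is $A+\alpha k^\perp\otimes k$, and its deformation matrix is
\begin{equation}\label{deform}
G\Big(I+\big(\textstyle\int\alpha\,dt\big)\,m^\perp\otimes m\Big).
\end{equation}

We shall use states of the form
\[
G=R_\phi\,U(e,\sigma),\qquad U(e,\sigma)=\begin{pmatrix}e&e\sigma\\0&1/e\end{pmatrix},
\]
where $R_\phi$ is the rotation through the angle $\phi$. For these,
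\begin{equation}\label{A11}
A_{21}-A_{12}=2\dot\phi-e^2\dot\sigma,\qquad A_{11}=\frac{\dot e}e\cos2\phi-e^2\dot\sigma\sin\phi\cos\phi ,
\end{equation}
and \eqref{aff} reads
\begin{equation}\label{sigma}
\frac d{dt}(e^2\dot\sigma-2\dot\phi)=e(b_2-b_1\sigma)\sin\phi-e^{-1}b_1\cos\phi .
\end{equation}
When $e$ and $\phi$ are given, this is a linear equation for $\sigma$.

\subsection{The operators $\cR$ and $\cS$}
Define
\begin{align*}
\cR[\psi]&=D\psi+2A_{11}\psi+\partial_1\psi\,\partial_2\psi,\\
\cS[\psi]&=\partial_1\big(D\psi-2A_{11}\psi-\partial_1\psi\,\partial_2\psi\big)
+\partial_2\big((\partial_1\psi)^2-(\partial_2\psi)^2-2(A_{12}+A_{21})\psi\big).
\end{align*}

\begin{lemma}\label{RS}
We have $D\Delta\psi+\{\psi,\Delta\psi\}=\partial_2^2\cR[\psi]+\partial_1\cS[\psi]$. If $\psi$ is compactly supported in $x_1$ and $\int\psi\,dx_1=\int x_1\psi\,dx_1=0$, then
\[
\int\cR[\psi]\,dx_1=\int\partial_1\psi\,\partial_2\psi\,dx_1 .
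\]
\end{lemma}

\begin{proof}
The relation $\partial_iD=D\partial_i+\sum_jA_{ji}\partial_j$ gives
\[
D\Delta\psi=\Delta D\psi+2A_{11}(\partial_2^2-\partial_1^2)\psi-2(A_{12}+A_{21})\partial_1\partial_2\psi .
\]
Taking the curl of $\dv(\nabla^\perp\psi\otimes\nabla^\perp\psi)$ gives
\[
\{\psi,\Delta\psi\}=(\partial_2^2-\partial_1^2)(\partial_1\psi\,\partial_2\psi)+\partial_1\partial_2\big((\partial_1\psi)^2-(\partial_2\psi)^2\big).
\]
Adding these proves the identity. After an integration by parts, $\int(D\psi+2A_{11}\psi)\,dx_1$ involves only the two moments of $\psi$ and their derivatives. This proves the second claim.
\end{proof}

\section{The constructions of the affine states and the wave amplitudes}\label{s4}

\subsection{The rescaled equations}
For a fixed $q\ge0$ we abbreviate
\[
\omega=\lambda_{q-1},\quad N=N_q,\quad \eps=\omega/N,\quad L=\log\omega,\quad \iota=\omega^{-1/2},\quad \tau=\omega(t-t_q).
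\]
In this section a prime denotes $d/d\tau$. Stage $q$ will take place within $0\le\tau\le L^{301}$.

The input of stage $q$ is a time $t_q$ and an affine state $(G^o,b^o)$ on $[t_q,t_q+\omega^{-9/10}]$, with
\begin{equation}\label{input}
G^o=U(e,\sigma^o),\qquad G^o(t_q)=I,\qquad \|G^o\|_{C^2}+|b^o|\le\omega^{1/10}.
\end{equation}
For $q=0$ we take $G^o=I$ and $b^o=0$. By \eqref{input}, the functions $e-1$, $e'$ and $e''$ are $O(\omega^{-4/5})$. We look for a state
\begin{equation}\label{Gq}
G_q=R_\phi U(e,\sigma),\qquad b_q=b^o+N^2e_2 ,
\end{equation}
where $\sigma$ has the same Cauchy data at $t_q$ as $\sigma^o$, and $\phi$ is a control. With $\phi=\eps\hp$ and $\sigma=\hs/\eps$, equation \eqref{sigma} becomes
\begin{equation}\label{hs}
(e^2\hs'-2\eps^2\hp')'=e\Big(1+\frac{b^o_2}{N^2}-\frac{b^o_1\hs}{\omega N}\Big)\frac{\sin\eps\hp}{\eps}-\frac{b_1^o\cos\eps\hp}{e\,\omega N}.
\end{equation}

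We first take $\hp=\hs_0''$, where $\hs_0$ vanishes near $\tau=0$ and is bounded in $C^4$. Then \eqref{hs} differs from $\hs''=\hs_0''$ by terms with coefficients $O(\omega^{-4/5})$. Two integrations over an interval of length at most $L^{301}$ give
\begin{equation}\label{close}
\|\hs-\hs_0\|_{C^2_\tau}=O(\iota).
\end{equation}

The waves will have $m=(\eps\mu,1)$ with $\mu\in\{1,2\}$, so that $k=R_\phi\big(\eps\mu/e,\ e(1-\mu\hs)\big)$. We allow $c$ in \eqref{wave} to be replaced by $c+\eps\mu N^2\gamma(\tau)$, and we call $\gamma$ a \emph{kick}. Set
\[
z=\Big(\frac{\beta}{N^2},\ \frac{|k|^2\alpha}{N}\Big),\qquad d=\eps\int\alpha\,dt,\qquad \hat c=\frac{c}{\eps N^2},\qquad w=z_1+\hat c\,d .
\]
The constant $\hat c$ equals $\mu+O(\iota)$, and \eqref{wave} becomes
\begin{equation}\label{z}
z_1'=-\frac{\hat c+\mu\gamma}{|k|^2}\,z_2,\qquad z_2'=\frac{k_1}{\eps}\,z_1,\qquad w'=-\frac{\mu\gamma}{|k|^2}\,z_2 .
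\end{equation}
With $K=1-\mu\hs_0$, we have $|k|^2=K^2+O(\iota)$ and $k_1/\eps=\mu-\hp K+O(\iota)$. The \emph{model system} is obtained by dropping the $O(\iota)$ terms.

\subsection{Steps and kicks}
Fix a nonzero function $f_0\ge0$ in $C_c^\infty(2\pi,3\pi)$. A \emph{step} is an interval $[\tau_1,\tau_1+4\pi+a_0]$ on which
\[
\hs_0(\tau_1+\tau)=f_0(\tau)\big(a_1+a_2\cos2\tau+a_3\sin2\tau+a_4\cos4\tau+a_5\sin4\tau\big).
\]
Here $a=(a_0,\dots,a_5)$ lies in a fixed ball, so small that $|a_0|\le1$ and $|\hs_0|+|\hs_0''|\le\frac1{10}$. On the \emph{idle part} $[\tau_1,\tau_1+2\pi]$ we have $\phi=0$. We shall concatenate at most $L^{300}$ steps.

\begin{lemma}\label{step}
There is an absolute constant $c_0>0$ such that the following holds with $H=\diag(1+c_0,(1+c_0)^{-1})$. Whatever the earlier steps, $a$ can be chosen so that the solution matrix for $z$ across the step, with $\gamma=0$, equals a prescribed one of $H$, $I$, $H^{-1}$. This holds for $\mu=1$ and $\mu=2$ simultaneously.
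\end{lemma}

\begin{proof}
In the model system, $Y=Kz_1$ satisfies $Y''+\mu^2K^{-2}Y=0$. At both ends of the step, $(Y,Y'/\mu)=(z_1,-z_2)$. For $a=0$ the solution matrix is $I$. In the variables $(Y,Y'/\mu)$, with $\tau$ measured from $\tau_1$, its first variation in $a$ is
\[
\Big(\mu a_0+\mu^2\!\int\hs_0\,d\tau\Big)\begin{pmatrix}0&1\\-1&0\end{pmatrix}
-\mu^2\!\int\hs_0\begin{pmatrix}-\sin2\mu\tau&\cos2\mu\tau\\ \cos2\mu\tau&\sin2\mu\tau\end{pmatrix}d\tau .
\]
Suppose this vanishes for $\mu=1$ and $\mu=2$. Then $a_0=0$, and $\hs_0$ is orthogonal to the five functions $1,\cos2\tau,\dots,\sin4\tau$. Their Gram matrix with weight $f_0$ is positive definite, so $a=0$.

Thus the model map from $a$ to $SL_2\times SL_2$ is a local diffeomorphism at $0$. The true map also takes values in $SL_2\times SL_2$. It is continuous, and $O(\iota)$-close to the model map by \eqref{close}. By Brouwer's degree, its image contains a fixed neighborhood of $(I,I)$.
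\end{proof}

\begin{lemma}\label{kick}
Consider a step with solution matrix $I$, and fix $\mu$. Let $V\in SL_2$ and $l\in\R^2$, with $|V-I|+|l|$ smaller than an absolute constant. There is a kick supported in the idle part, with $\|\gamma\|_{C^n_\tau}\le C_n(|V-I|+|l|)$ for all $n$, for which the step maps $(z,w)$ to $(Vz,\ w+l\cdot z)$.
\end{lemma}

\begin{proof}
Let $\gamma(\tau_1+\tau)$ be $f_0(\tau+2\pi)$ times a linear combination of
\[
1,\quad\cos\mu\tau,\quad\sin\mu\tau,\quad\cos2\mu\tau,\quad\sin2\mu\tau .
\]
The map from the five coefficients to $(V,l)$ is uniformly bounded in $C^2$ near $0$, and it sends $0$ to $(I,0)$.

On the idle part, the unkicked model system is a rotation with angular speed $\mu$. So, up to $O(\iota)$, the first variation of $l$ is $-\mu\int\gamma\,(\sin\mu\tau,\cos\mu\tau)\,d\tau$. As in Lemma \ref{step}, the first variation of $V$ is an invertible linear function of the integrals of $\gamma$ against $1$, $\cos2\mu\tau$ and $\sin2\mu\tau$, up to $O(\iota)$. Hence the differential at $0$ has a uniformly bounded inverse, and the inverse function theorem applies.
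\end{proof}

Let $n_0$ be the least integer with $W:=(1+c_0)^{n_0}\ge N_{q+1}$. A \emph{stroke} of type $\pm$ consists of $n_0$ steps with matrix $H^{\pm1}$, one step with matrix $I$, and $n_0$ steps with matrix $H^{\mp1}$. Without a kick, its solution matrix is $I$. With a kick in the middle step, it acts by
\[
(z,w)\mapsto\big(H^{\mp n_0}VH^{\pm n_0}z,\ w+l\cdot H^{\pm n_0}z\big).
\]
Therefore, for any bounded number $r$, a kick of size $O(1/W)$ realizes any one of the maps
\begin{equation}\label{moves}
\begin{aligned}
z_2&\mapsto z_2+rz_1&&(\text{type }+),\\
w&\mapsto w+rz_1&&(\text{type }+),\\
z_1&\mapsto z_1+rz_2&&(\text{type }-),
\end{aligned}
\end{equation}
and leaves the other two variables unchanged.

\subsection{The states $G_q$ and $G_q^c$}
Put
\[
n_1=\lceil\log_2N_{q+2}\rceil,\qquad n_2=\lceil2\log_2\lambda_{q+3}\rceil,\qquad n=2+C_0n_1(n_2+1),
\]
where $C_0$ is a large absolute integer. Stage $q$ begins with $n$ strokes of alternating types, which end at a time $\tau_*$. Since $\log\lambda_{q+3}=L^{256}$, $\log N_{q+2}=L^{32}$ and $\log N_{q+1}=L^8$, they contain at most $L^{300}$ steps.

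On $[\tau_*,\tau_*+\frac15]$ we use the feedback control
\[
\hp=\frac{\eta(\tau)}{\eps}\arctan\frac{\eps}{e^2(1-\hs)} .
\]
Here $\eta$ is a fixed smooth cutoff, increasing from $0$ near $\tau_*$ to $1$ for $\tau\ge\tau_*+\frac1{20}$. After this substitution, the coefficient of $\hs''$ in \eqref{hs} is $1+O(\iota)$, and the equation has the form $\hs''=\eta/(1-\hs)+O(\iota)$. Its data at $\tau_*$ are $O(\iota)$. So the solution exists on this interval, with $|\hs|\le\frac1{10}$ and $0\le\hp\le2$.

Let $t_{q+1}$ correspond to $\tau=\tau_*+\frac1{10}$. For $t\ge t_{q+1}$ and $\mu=1$, the feedback gives $k_1=0$ and $k_2>0$. It follows that $G_q(t)G_q(t_{q+1})^{-1}$ is upper triangular. We take this curve and the vector $G_q(t_{q+1})^{-T}b_q$ as the input $(G^o,b^o)$ of stage $q+1$. It is defined for a time $1/(10\omega)$, and its norm in \eqref{input} is at most $N^4$. Thus \eqref{input} holds at stage $q+1$.

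The times $t_q$ converge to a limit less than $t_0+\frac12$. After a translation in time, this limit is $1$. All the states $G_q$ are then defined on $[t_q,1]$.

The rotation $\phi$ of stage $q+1$ has to be supplied by generation $q$. For this purpose, let $G_q^c=G_q$ for $t\le t_{q+1}$, and
\[
G_q^c=R_\phi\,U(e,\sigma^c)\,G_q(t_{q+1})\qquad\text{for }t\ge t_{q+1}.
\]
Here $\phi,e,\sigma^o,b^o$ are those of stage $q+1$, and $\sigma^c$ solves \eqref{sigma} with $b=b^o$ and with the Cauchy data of $\sigma^o$. Since $\phi$ vanishes near $t_{q+1}$, the pair $(G_q^c,b_q)$ is a smooth affine state. We also use this definition for $q=-1$, with $G_{-1}=I$ and $b_{-1}=0$. We write $A_q,B_q$ and $A_q^c,B_q^c$ for the corresponding gradients.

Let $\Sigma_q=\diag(\eps,1)$. Let $\cU(\tau,\tau')$ be the solution matrix for $z$ with $\gamma=0$, computed with the state $G_q^c$.

\begin{lemma}\label{states}
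{\rm(i)} The matrix $\hat G=\Sigma_qG_q\Sigma_q^{-1}$ is bounded, with $\hat G_{22}\ge\frac12$ and $|\hat G_{12}|\le1$. On idle parts, $\hat G_{21}=0$.

\noindent{\rm(ii)} We have $G_q\in\cP(N_q)$, $G_q^c-G_q\in\cN(\lambda_q)$ and $\|G_q^c-G_q\|_{C^1}\le\lambda_q^{-10}$.

\noindent{\rm(iii)} On $[t_q,1]$ we have $|\cU|\le CW^2$. The integral of $(A_q^c)_{11}$ over any time interval is bounded by $C$ in absolute value.
\end{lemma}

\begin{proof}
(i) This follows from
\[
\hat G=\begin{pmatrix}1&\hs\\ \hp&1+\hp\hs\end{pmatrix}+O(\iota),\qquad \hat G_{21}=\eps^{-1}e\sin\phi .
\]

(ii) Let $m_{q,j}$ be the $C^j$ norm of the input $G^o$ of stage $q$, for $j\ge2$. Differentiating \eqref{hs} bounds $\hs$ and $\hp$ in $C^j_t$ by $C_j(\omega+m_{q,j})^{C_j}$. No derivative is lost, and so
\[
m_{q+1,j}\le C_j(N_q+m_{q,j})^{C_j},
\]
after enlarging $C_j$. Since $\log N_{q+1}/\log N_q\to\infty$, the ratio $\log(2+m_{q+1,j})/\log N_q$ stays bounded. Hence $G_q\in\cP(N_q)$ and $\hp\in\cP(\lambda_{q-1})$.

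At stage $q+1$ we thus have $\phi=\lambda_qN_{q+1}^{-1}\hp\in\cN(\lambda_q)$, and $\|\phi\|_{C^2}\le C\lambda_q^3/N_{q+1}$. The function $\sigma^o$ solves \eqref{sigma} with $\phi=0$. Subtracting this from the equation for $\sigma^c$ and integrating gives the two bounds on $G_q^c-G_q$.

(iii) At the end of any step, $\cU(\tau,0)$ is a power $H^j$ with $|j|\le n_0$. The coefficients in \eqref{z} are bounded, and $\det\cU=1$. This gives the first bound. By \eqref{A11} and \eqref{hs},
\[
(A_q)_{11}\,dt=(-\hs'\hs''+O(\iota))\,d\tau .
\]
Since $\hs'$ is bounded, the second bound follows from this and (ii).
\end{proof}

\subsection{The wave amplitudes}\label{schedule}
The first two strokes of stage $q$ are left empty. The others are divided into $n_2+1$ consecutive blocks of $C_0n_1$ strokes. Each block carries one wave, with $z=0$ and $d=0$ at its beginning. We write $\gamma_j$ for the kick in stroke $j$; it may be zero. All amplitudes are computed with the state $G_q^c$.

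Let $z_*=(2^{-n_1},0)$. To \emph{insert} or \emph{remove} $z_*$ in an unkicked stroke $j$ beginning at $\tau_j$, we add to the equation for $z$ the source
\[
f_j=\pm\eta'(\tau-\tau_j)\,\cU(\tau,\tau_j)z_* .
\]
Here $\eta$ is a fixed cutoff which increases from $0$ to $1$ inside $(0,1)$. The stroke then maps $z$ to $z\pm z_*$, and it changes $w$ by $O(2^{-n_1})$. Since $2^{n_1}\ge N_{q+2}$, we have $f_j\in\cN(\lambda_{q+1})$.

Every matrix in a fixed compact subset of $SL_2$ is a product of boundedly many triangular unipotent matrices with bounded entries. So, by \eqref{moves}, $O(n_1)$ strokes suffice to carry any vector with length in $[2^{-n_1},2^{n_1}]$ to any other such vector. The intermediate vectors can be kept within a constant times the larger of the two lengths.

The first $n_2$ waves are the \emph{stirring waves}. For each of them we perform the following operations, filling the block with unkicked strokes where necessary:
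\begin{enumerate}
\item insert $z_*$ in the first stroke;
\item carry $z_*$ to $(1,0)$;
\item add $10\hat c$ to $w$;
\item carry $(1,0)$ back to $z_*$;
\item remove $z_*$ in the last stroke.
\end{enumerate}
At the end of the block, $z=0$ and $d=w/\hat c\in[9,11]$. The value of $\mu$ is chosen below.

The last block carries the \emph{final wave}, with $\mu=1$. We insert $z_*$ and carry it to the vector for which the subsequent unkicked evolution gives
\begin{equation}\label{final}
\alpha(t_{q+1})=0,\qquad \beta(t_{q+1})\,k(t_{q+1})=N_{q+1}^2e_2 .
\end{equation}
That vector has length comparable to $N_{q+1}^2/N^2$, so this is possible. For all the waves,
\begin{equation}\label{zbound}
|z|+|d|\le N_{q+1}^4,\qquad z,d\in\cP(N_{q+1}).
\end{equation}

\begin{lemma}\label{next}
For $t\ge t_{q+1}$, add to the state $(G_q^c,b_q)$ the final wave with a profile satisfying $P''=1$. The resulting flow has velocity gradient $A_{q+1}$ and temperature gradient $B_{q+1}$.
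\end{lemma}

\begin{proof}
Base all deformations at $t_{q+1}$, where $k$ is vertical, and use the notation of stage $q+1$. By \eqref{deform}, the total deformation is $R_\phi U(e,\tilde\sigma)$, with
\[
\tilde\sigma=\sigma^c-|k(t_{q+1})|^2\int_{t_{q+1}}^t\alpha\,dt' .
\]
The total flow is affine and has no heat source. By \eqref{final}, its temperature gradient at $t_{q+1}$ is $b^o+N_{q+1}^2e_2=b_{q+1}$, and $\tilde\sigma$ has the Cauchy data of $\sigma^o$. Thus $\tilde\sigma$ solves the same linear initial value problem \eqref{sigma} as the function $\sigma$ in \eqref{Gq}.
\end{proof}

For $t\in[t_q,t_{q+1}]$, let $\mathsf A=A_q+\alpha k^\perp\otimes k$, where $\alpha$ and $k$ belong to the current wave. Define $\xi$ by
\[
\dot\xi=-\mathsf A^T\xi,\qquad \xi(t_0)=(0,M).
\]
Put $\hat\xi=\Sigma_q^{-1}G_q^T\xi$ and $\hat m=(\mu,1)$. By \eqref{deform}, during a wave $\hat\xi$ evolves from its initial value $\hat\xi_0$ according to
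\begin{equation}\label{xihat}
\hat\xi=\hat\xi_0-d\,(\hat m^\perp\cdot\hat\xi_0)\,\hat m .
\end{equation}
For at least one $\mu\in\{1,2\}$ we have $|\hat m^\perp\cdot\hat\xi_0|\ge|\hat\xi_0|/4$. We choose such a $\mu$ for each stirring wave. Since $d\ge9$ at the end of its block, each stirring wave at least doubles $|\hat\xi|$.

\begin{lemma}\label{growth}
The curve $\xi$ satisfies \eqref{c3}. Moreover, if $\dot\xi^*=-\mathsf A^T\xi^*$ and $s\in[t_q,t_{q+1}]$, then
\[
|\xi^*(t)|\le\lambda_{q+2}^{-1/4}\,|\xi^*(s)|\,|\xi(t)|\qquad\text{for all }t\ge s .
\]
\end{lemma}

\begin{proof}
Let $P_q=N_{q+1}^C$, with $C$ large. By \eqref{zbound} and \eqref{xihat}, for $t_q\le s\le t\le t_{q+1}$ we have
\[
|\mathsf A(t)|\le P_q,\qquad |\xi(s)|\le P_q|\xi(t)| .
\]
From the beginning of the last block until $t_{q+1}$, we also have
\[
|\xi(t)|\ge2^{n_2}P_q^{-1}|\xi(t_q)|\ge\lambda_{q+3}|\xi(t_q)| .
\]
Since $M\ge\lambda_2$, it follows that $|\xi(t_q)|\ge\lambda_{q+2}$ for all $q$, and \eqref{c3} follows. It also follows that $|\xi(s)|\le P_q^2|\xi(t)|$ whenever $s\le t$ and $t\in[t_q,t_{q+1}]$.

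The Wronskian $\mathsf w=\xi^\perp\cdot\xi^*$ is constant, and $|\mathsf w|\le|\xi^*(s)||\xi(s)|$. Write
\[
\xi^*=r\,\xi+\mathsf w\,|\xi|^{-2}\xi^\perp .
\]
Then $\dot r=-\mathsf w\,|\xi|^{-4}\,\xi^\perp\cdot(\mathsf A+\mathsf A^T)\xi$. Consequently
\[
\frac{|\xi^*(t)|}{|\xi^*(s)|\,|\xi(t)|}\le\frac1{|\xi(s)|}+\frac{|\xi(s)|}{|\xi(t)|^2}+2\int_s^t|\mathsf A|\frac{|\xi(s)|}{|\xi|^2}\,dt'
\le C\sum_{q'\ge q}P_{q'}^3\lambda_{q'+2}^{-1/2}.
\]
The last sum, including the constant, is at most $\lambda_{q+2}^{-1/4}$.
\end{proof}

\section{The construction of the first perturbation}\label{s5}

\subsection{Cells, slabs and cores}
Write $\lambda=\lambda_q$, and let
\[
Q=\{|y_1|<\lambda^{-4},\ |y_2|<\lambda^{-3}\},\qquad Q_s=(1-s\lambda^{-1/2})Q .
\]
The induction hypothesis is the following.

\medskip
\noindent$(H_q)$ \emph{There are finitely many disjoint cells
\[
X(t)+G_q(t)\Sigma_q^{-1}Q,\qquad t_q\le t\le1,
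\]
contained in $\{0<x_1<\pi\}$, on each of which
\[
v_q=\dot X+A_q(x-X),\qquad \theta_q=B_q\cdot(x-X)+\vartheta(x_2,t).
\]
Here $X\in\cP(N_q)$ and $\partial_2\vartheta\in\cN(\lambda_q)$.}
\medskip

We perturb the flow inside each cell, and extend the perturbation by symmetry in $x_1$. Since $X\in\cP(N_q)$, passing to the coordinates $x-X$ does not affect any of the estimates below.

Material coordinates are defined by $x=G_q\Sigma_q^{-1}y$. We subdivide $Q_6$ into horizontal \emph{slabs} of height $2\lambda^{-5}$, discarding what is left over. In a slab, let $\tilde y_2$ denote $y_2$ measured from the midline, and put $r_j=(1-j/\lambda)\lambda^{-5}$.

For $1\le j\le n$, choose a cutoff $\chi_j(y_2)\in\cP(\lambda_q)$. In each slab it equals $1$ near $\{|\tilde y_2|\le r_j\}$ and is compactly supported in $\{|\tilde y_2|<r_{j-1}\}$. The $j$-th \emph{ring} and the \emph{core} of the slab are
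\[
\{r_j\le|\tilde y_2|\le r_{j-1}\}\qquad\text{and}\qquad\{|y_1|\le(1-7\lambda^{-1/2})\lambda^{-4},\ |\tilde y_2|\le r_n\}.
\]
Since $n\le L^{300}$, the cores fill all but a fraction $C\lambda^{-1/2}$ of the cell.

It is convenient also to use the coordinates $(y_1,\bar y)$, where $\bar y=x_2/\hat G_{22}$. By Lemma \ref{states}(i),
\[
y_1=\eps\hat G_{22}x_1-\hat G_{12}x_2,\qquad |\bar y-y_2|\le C\lambda^{-4}.
\]
Let $\bar Q_s$ be the set on which $(y_1,\bar y)\in Q_s$. Then $\bar Q_2$ lies inside the cell. By Lemma \ref{states}(ii), $\bar Q_5$ contains the \emph{inner cell} $G_q^c\Sigma_q^{-1}Q_6$.

The set $\bar Q_2$ contains two \emph{side strips}, one on the left and one on the right, on which
\[
(1-3\lambda^{-1/2})\lambda^{-4}<|y_1|<(1-2\lambda^{-1/2})\lambda^{-4}.
\]
In the rest of this section, $D$, $\cR$ and $\cS$ are formed with $A_q$.

\subsection{Prescribing the horizontal momentum flux}

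\begin{lemma}\label{flux}
Let $F(x_2,t)\in\cN(\lambda_q)$ be supported in $\{|\bar y|\le(1-3\lambda^{-1/2})\lambda^{-3},\ \tau\ge1\}$. In either side strip there is a compactly supported $\psi\in\cN(\lambda_q)$, vanishing for $\tau\le\frac12$, such that
\[
\int\cR[\psi]\,dx_1=F .
\]
\end{lemma}

\begin{proof}
The strip has $y_1$-width $\ell=\lambda^{-9/2}$. Let $Z_+(y_1)$ and $Z_-(y_1)$ be rescaled copies of the second derivative of a fixed bump function, supported in the two halves of the strip. Put
\[
g_\pm=Z_\pm(y_1)\cos(\lambda^5x_2)\pm\ell Z_\pm'(y_1)\sin(\lambda^5x_2).
\]
These functions have vanishing $x_1$-moments of orders $0$ and $1$. Changing variables from $x_1$ to $y_1$, and using $|\partial_2y_1|\le1$, we find
\[
\mathsf m_\pm(x_2,t):=\int\partial_1g_\pm\,\partial_2g_\pm\,dx_1=\big(\pm\lambda^5\ell+O(1)\big)\int(Z_\pm')^2\,dy_1 .
\]
Since $\lambda^5\ell=\lambda^{1/2}$, we have $\pm\mathsf m_\pm\ge1$, and $|\mathsf m_\pm|^{-1/2}\in\cP(\lambda_q)$.

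Let $\chi(x_2,t)\in\cP(\lambda_q)$ equal $1$ on $\supp F$, with support in the vertical range of $\bar Q_2$ and in $\{\tau>\frac12\}$. Let $j_q$ be the largest $j\le q$ for which $\|F\|_{C^j}\le\lambda^{-2j}$, or $0$ if there is none. Put $\epsilon=\lambda^{-j_q}$. Then $j_q\to\infty$, so both $\epsilon$ and $F/\epsilon$ lie in $\cN(\lambda_q)$. Define
\[
P_\pm=\tfrac12(\epsilon\chi\pm F/\epsilon),\qquad \psi=\sum_\pm P_\pm|\mathsf m_\pm|^{-1/2}g_\pm .
\]
The two terms have disjoint supports, and $\int g_\pm\partial_1g_\pm\,dx_1=0$. By Lemma \ref{RS},
\[
\int\cR[\psi]\,dx_1=P_+^2-P_-^2=F.\qedhere
\]
\end{proof}

\subsection{The controls}
The next perturbation has three tasks. It cancels $\vartheta$, it changes $G_q$ into $G_q^c$, and it supplies the kicks. Each kick acts only where the corresponding $\chi_j$ is nonzero.

\begin{lemma}\label{prepare}
There is a solution $(\psi',\theta')\in\cN(\lambda_q)$ of \eqref{pert}, compactly supported in the cell and vanishing for $\tau\le\frac12$, with the following properties. The perturbed velocity equals $A_q^cx$ on the inner cell. For $\tau\ge2$, the perturbed temperature $\theta^b$ satisfies there
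\begin{equation}\label{thetab}
\nabla\theta^b=B_q^c+N^2\sum_j\gamma_j(\tau)\chi_j(y_2)\nabla y_2 .
\end{equation}
The change in the heat source lies in $\cN(\lambda_q)$.
\end{lemma}

\begin{proof}
Let $\psi^*$ be the quadratic form with $\nabla^\perp\psi^*=(A_q^c-A_q)x$. Put
\[
\theta^*=(B_q^c-B_q)\cdot x-\eta(\tau)\big(\vartheta(x_2,t)-\vartheta(0,t)\big)+N^2\sum_j\gamma_j(\tau)\int_0^{y_2}\chi_j ,
\]
where $\eta=0$ for $\tau\le1$ and $\eta=1$ for $\tau\ge2$.

Kicks occur only on idle parts, and there $y_2$ is a function of $(x_2,t)$. So the last two terms of $\theta^*$ are independent of $x_1$. Both $G_q$ and $G_q^c$ satisfy \eqref{aff}, and therefore $(\psi^*,\theta^*)$ solves \eqref{pert}. It vanishes for $\tau\le1$. It lies in $\cN(\lambda_q)$ by $(H_q)$, Lemma \ref{states}(ii), and the bound $W\ge N_{q+1}$.

It remains to localize this pair. For compactly supported $\psi$, put
\[
\Theta[\psi]=\cS[\psi]+\partial_2^2\int_{-\infty}^{x_1}\cR[\psi]\,dx_1 .
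\]
By Lemma \ref{RS}, $(\psi,\Theta[\psi])$ solves \eqref{pert}. Let $\psi^1$ be $\psi^*$ times a cutoff which equals $1$ on $\bar Q_4$ and is supported in $\bar Q_3$. On $\bar Q_4$ the difference $\theta^*-\Theta[\psi^1]$ has zero $x_1$-derivative, so it is a function of $(x_2,t)$.

Integrate this function twice in $x_2$, starting from $0$. Multiply the result by a cutoff in $\bar y$ which equals $1$ on $\bar Q_5$ and is supported in the vertical range of $\bar Q_4$. Call the product $F_L$, and put
\[
F_R=-F_L-\int\cR[\psi^1]\,dx_1 .
\]
Apply Lemma \ref{flux} to $F_L$ in the left strip and to $F_R$ in the right strip. This gives functions $\psi_L$ and $\psi_R$. Define
\[
\psi'=\psi^1+\psi_L+\psi_R,\qquad \theta'=\Theta[\psi'] .
\]

The three summands have disjoint supports, so $\int\cR[\psi']\,dx_1=0$. Hence $\theta'$ is compactly supported in the cell. On $\bar Q_5$ we have $\psi'=\psi^*$ and
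\[
\theta'=\Theta[\psi^1]+\partial_2^2F_L=\theta^* .
\]
All the functions constructed lie in $\cN(\lambda_q)$. So does \eqref{heat}, because $\nabla\theta_q\in\cP(\lambda_q)$ on the cell.
\end{proof}

\section{The construction of the waves and their estimates}\label{s6}

We now work in one slab of an inner cell, on the background given by Lemma \ref{prepare}. In this section the material coordinates $y$, the vector $k$ and the operators $D,\cR,\cS$ are formed with $G_q^c$. Put $\Lambda=\lambda_{q+1}$.

Fix a $2\pi$-periodic profile $\Psi\in\cP(\lambda_q)$ with zero mean, such that $|\Psi'|\le\pi$ and
\[
\Psi'(\zeta)=\zeta\qquad\text{for }|\zeta|\le\pi-1/\lambda .
\]
This set of phases, taken modulo $2\pi$, is the \emph{plateau}.

\subsection{The main perturbation}
Consider the $i$-th wave of Section \ref{schedule}. Let
\[
\ell_i=(1-6\lambda^{-1/2})\lambda^{-4}-4i\lambda^{-5}.
\]
Let $\varkappa_i\in\cP(\lambda_q)$ be a function of $y_1+\tilde y_2/\mu$. It equals $1$ where this variable is at most $\ell_i-\lambda^{-5}$ in absolute value, and it vanishes where it is at least $\ell_i$. Within the slab, $\varkappa_i=1$ near the core and near the support of $\varkappa_{i'}$ for every $i'>i$. Since $k\cdot x=\mu y_1+y_2$, the cutoff $\varkappa_i$ is a function of $k\cdot x$ alone.

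By \eqref{thetab},
\[
k^\perp\cdot\nabla\theta^b=c+\eps\mu N^2\sum_j\gamma_j\chi_j(y_2).
\]
For each $y_2$, solve \eqref{z} with zero initial data, with the kick $\sum_j\gamma_j\chi_j(y_2)$, and with the source $\sum_j\chi_j(y_2)f_j$. The last sum runs over the insertion and removal strokes of this wave. We obtain functions $\alpha(y_2,t)$ and $\beta(y_2,t)$ with
\begin{equation}\label{ab}
D(|k|^2\alpha)=k_1\beta+F_1,\qquad D\beta=-(k^\perp\cdot\nabla\theta^b)\,\alpha+F_2 ,
\end{equation}
where $F_1,F_2\in\cN(\Lambda)$.

We treat the phase $\zeta=\Lambda k\cdot x$ as an independent periodic variable. Thus $\nabla$ is replaced by $\nabla+\Lambda k\partial_\zeta$, while $D$ acts at fixed $\zeta$. These operators obey the same commutation relations as before, so Lemma \ref{RS} remains valid. We denote the mean in $\zeta$ by $\langle\cdot\rangle$, and the remaining oscillating part by a tilde.

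Let $\partial_\Lambda$ be the total derivative with respect to $k\cdot x$. Set
\begin{gather*}
P=\Lambda^{-2}\varkappa_i\Psi(\zeta),\qquad \psi^p=\alpha P,\qquad \theta^p=\beta\,\partial_\Lambda P,\\
E_1=F_1\,\partial_\Lambda^2P,\qquad E_2=F_2\,\partial_\Lambda P .
\end{gather*}
Wherever $\alpha$ and $\beta$ are independent of $y_2$, the pair $(\psi^p,\theta^p)$ is an exact plane wave with sources $E_1$ and $E_2$.

\subsection{The corrections}
We seek formal series
\[
\psi=\psi^p+\sum_{j\ge0}\Lambda^{-j-2}\psi^{(j)},\qquad \theta=\theta^p+\sum_{j\ge1}\Lambda^{-j-1}\theta^{(j)},\qquad \tilde\psi^{(0)}=0,
\]
which vanish before the block of the wave and satisfy
\begin{align}
\big(D\Delta\psi+\{\psi,\Delta\psi\}-\partial_1\theta\big)^{\sim}&=E_1,\label{f1}\\
\big(D\theta+\{\psi,\theta^b+\theta\}\big)^{\sim}&=E_2,\label{f2}\\
\langle\cR[\psi]\rangle=0,\qquad\langle\theta\rangle&=\langle\cS[\psi]\rangle .\label{f3}
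\end{align}
By Lemma \ref{RS}, the conditions \eqref{f3} make the mean of the vorticity equation hold as well. The mean of \eqref{heat} is left in the heat source.

These equations determine the coefficients recursively. The leading orders of \eqref{f1} and \eqref{f2} hold by \eqref{ab}. A bracket contains at most one factor of $\Lambda$, because $k^\perp\cdot k=0$. So for $j\ge1$, the order $\Lambda^{-j}$ of \eqref{f1} and the order $\Lambda^{-j-1}$ of \eqref{f2} have the form
\begin{equation}\label{rec}
\begin{aligned}
D\big(|k|^2\partial_\zeta^2\tilde\psi^{(j)}\big)-k_1\partial_\zeta\tilde\theta^{(j)}&=S_1^{(j)},\\
D\tilde\theta^{(j)}+(k^\perp\cdot\nabla\theta^b)\,\partial_\zeta\tilde\psi^{(j)}&=S_2^{(j)} .
\end{aligned}
\end{equation}
The sources have zero mean. They are differential polynomials in the main perturbation and the coefficients of index less than $j$. After one integration in $\zeta$ of the first equation, \eqref{rec} is the system \eqref{ab} for $(\partial_\zeta\tilde\psi^{(j)},\tilde\theta^{(j)})$ with new sources. We solve it along the trajectories $y=\mathrm{const}$.

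Next, the order $\Lambda^{-j-2}$ of $\langle\cR[\psi]\rangle=0$ reads
\begin{equation}\label{recmean}
(D+2A_{11})\langle\psi^{(j)}\rangle=S_3^{(j)},\qquad j\ge0 .
\end{equation}
Its source involves only $\tilde\psi^{(j)}$ and earlier terms. Finally, the order $\Lambda^{-j-1}$ of the second equation in \eqref{f3} gives $\langle\theta^{(j)}\rangle$ in terms of coefficients of lower index.

All these operations are local in $y$. In particular, every coefficient is supported in $\supp\varkappa_i\cap\supp\chi_{j_0}$, where $j_0$ is the insertion stroke.

\begin{lemma}\label{structure}
{\rm(i)} Near $\{|\tilde y_2|\le r_{j-1}\}$, until stroke $j$ begins, all the corrections have zero oscillating part and depend only on $(k\cdot x,t)$. Near $\{|\tilde y_2|\le r_n\}$ this holds for all times. At such points, $\alpha$ and $\beta$ are the amplitudes of Section \ref{schedule}.

\noindent{\rm(ii)} If in addition $\varkappa_i=1$ near the point, then the corrections to $\theta$ vanish and those to $\psi$ depend only on $t$.

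\noindent{\rm(iii)} On the support of any later wave, the $i$-th wave has $\nabla\psi=0$ and $\theta=0$ after its own block, term by term.
\end{lemma}

\begin{proof}
In the region described in (i), every cutoff $\chi_{j'}$ that has acted so far equals $1$. So $\alpha$, $\beta$ and $k^\perp\cdot\nabla\theta^b$ depend only on $t$.

Suppose the claim holds for all indices below a given one. Then all the terms entering the sources in \eqref{rec} are functions of $(k\cdot x,\zeta,t)$, and their mutual brackets vanish. The mean corrections contribute no oscillating linear terms. The main perturbation solves the linear equations with the right sides $E_1$ and $E_2$. Hence the sources in \eqref{rec} vanish.

The source in \eqref{recmean} depends only on $(k\cdot x,t)$. Where $\varkappa_i=1$, it depends only on $t$. There $\langle\cS[\psi]\rangle=0$, since $\cS$ is a divergence. This proves (i) and (ii).

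A later wave is supported where $\varkappa_i=1$, and where the cutoff of the removal stroke of the $i$-th wave equals $1$. At the end of that stroke we therefore have $\alpha=\beta=0$ there, and the conclusion of (ii) holds. Every source in \eqref{rec} contains an oscillating factor, so the oscillating parts stay zero afterwards. Equation \eqref{recmean} is then homogeneous. This proves (iii).
\end{proof}

\begin{lemma}\label{bounds}
The functions $\alpha$ and $\beta$ lie in $\cP(N_{q+1})$. For each fixed $j$, so do $\psi^{(j)}$ and $\theta^{(j)}$, as functions of $(x,\zeta,t)$.
\end{lemma}

\begin{proof}
Consider a point of the $j'$-th ring. Until stroke $j'$ begins, Lemma \ref{structure}(i) and \eqref{zbound} control $\alpha$ and $\beta$ near this point, and the oscillating corrections vanish.

From then on, only the kick $\gamma_{j'}\chi_{j'}$ acts near the point. So the solution matrix of \eqref{z} between any two later times is a product of at most three factors. Two of them are of the form $\cU$. The third is a solution matrix across part of a single idle interval, where the coefficients are bounded and lie in $\cP(\lambda_q)$. By Lemma \ref{states}, the product lies in $\cP(N_{q+1})$, uniformly over the rings.

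Duhamel's formula now bounds $\alpha$, $\beta$ and the solutions of \eqref{rec} in terms of their sources. Where $|\tilde y_2|\le r_n$, Lemma \ref{structure}(i) applies at all times. Equation \eqref{recmean} has a bounded solution factor by Lemma \ref{states}(iii). The lemma follows by induction on $j$.
\end{proof}

This lemma is the reason for using nested rings. In the core, the amplitude changes by factors larger than any power of $\Lambda$. Yet each correction is exposed to at most one kick.

\subsection{Estimates on the errors}
Truncate both series after the index $J$. The truncated series, the left side of \eqref{pert} minus its right side, and the expression \eqref{heat} are then polynomials in $\Lambda^{-1}$. Apart from $E_1$ and $E_2$, the vorticity error and the oscillating part of \eqref{heat} contain only powers $\Lambda^{-j}$ with $j>J$. The mean of \eqref{heat} contains only powers with $j\ge2$.

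Let $J_q$ be the largest $J\le q$ for which, for every wave of generation $q$, the $C^J$ norms of the coefficients of these polynomials have sum at most $\Lambda^{1/(J+1)}$. If there is no such $J$, put $J_q=0$. By Lemma \ref{bounds}, $J_q\to\infty$.

Truncate at $J_q$, and substitute $\zeta=\Lambda k\cdot x$. Sum over all waves, slabs and cells, and extend by symmetry. Call the result $(\psi'',\theta'')$. By Lemma \ref{structure}(iii), different waves do not interact, so their errors simply add. Each derivative costs at most a factor $\Lambda^{1+o(1)}$ on oscillating terms. We obtain the following three statements.

\smallskip
\noindent(W1) We have $\psi'',\theta''\in\cP(\Lambda)$. For $s\in[0,1]$,
\[
\sup_t\big(\|\nabla\psi''\|_{C^s}+\|\theta''\|_{C^s}\big)\le\Lambda^{s-1+o(1)} .
\]

\noindent(W2) The vorticity error
\[
\mathcal E=D\Delta\psi''+\{\psi'',\Delta\psi''\}-\partial_1\theta''
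\]
lies in $\cN(\Lambda)$ and is odd in $x_1$. By Lemma \ref{structure}(ii), it vanishes in the cores for $t\ge t_{q+1}$.

\smallskip
\noindent(W3) The change \eqref{heat} in the heat source lies in $\cN(\lambda_q)$. Indeed, its oscillating part lies in $\cN(\Lambda)$. Its mean part does not depend on $\zeta$, and so it is $O(\Lambda^{-1})$ in every $C^k$.

\section{Proof of Proposition \ref{main}}\label{s7}

\subsection{The initial flow}
Let $\Omega$ be the rectangle obtained from $[0,\pi]\times[0,2\pi]$ by removing a margin of width $1/\lambda_{-1}$. We use coordinates centered in $\Omega$. With the functions of stage $0$, put
\[
k=(G_{-1}^c)^{-T}e_2,\qquad \alpha=\dot\sigma^c-\dot\sigma .
\]
Let $\Psi$ be a profile whose plateau is $|\zeta|\le\pi-1/\lambda_{-1}$. For $t\ge t_0$, let $\psi_0$ be a smooth odd function such that, on $\Omega$,
\[
\nabla^\perp\psi_0=A_{-1}^cx+\lambda_0^{-1}\alpha\,k^\perp\Psi'(\lambda_0k\cdot x).
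\]
We obtain it by cutting off the corresponding stream function. It vanishes near $t_0$, and we extend it by zero to earlier times. Define
\[
\theta_0=\int_0^{x_1}\big(\partial_t\Delta\psi_0+\{\psi_0,\Delta\psi_0\}\big)\,dx_1 ,
\]
in the original coordinates. Then $(\psi_0,\theta_0)$ is a planar flow.

Tile the plane by translates of $\Sigma_0^{-1}Q$. As cells, take the tiles which at time $t_0$ lie in the plateau and at distance at least $1/\lambda_{-1}$ from the complement of $\Omega$. They cover all but $C/\lambda_{-1}$ of the half torus. They stay in $\Omega$, by Lemma \ref{states}(ii) and because the wave moves particles by at most $CN_0/\lambda_0$.

By \eqref{deform}, their deformation is $G_0$. By \eqref{aff}, $\partial_1\theta_0=(B_0)_1$ on them. Thus $(H_0)$ holds; its asymptotic conditions are empty for a single value of $q$.

\subsection{The induction step}
Assume $(H_q)$. Using Lemma \ref{prepare} and Section \ref{s6}, define
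\[
\psi_{q+1}=\psi_q+\psi'+\psi'',\qquad
\theta_{q+1}=\theta_q+\theta'+\theta''+\theta''',\qquad
\theta'''=\int_0^{x_1}\mathcal E\,dx_1 .
\]
Since $\mathcal E$ is odd, $\theta'''$ is periodic and even. So $(\psi_{q+1},\theta_{q+1})$ is a planar flow, and it agrees with $(\psi_q,\theta_q)$ for $t\le t_q$.

We now construct $\Gamma$ on $[t_q,t_{q+1}]$. It is even in $x_1$ and transported by $v_{q+1}$, except at the following times, when it is multiplied by a cutoff with values in $[0,1]$.
\begin{itemize}
\item At time $t_q$ we use a cutoff supported in the cores. In the coordinates $y$, it vanishes within distance $\lambda^{-6}$ of their complement, and it equals $1$ beyond distance $2\lambda^{-6}$.
\item At the beginning of each block we use a cutoff in the phase $\zeta$ of the corresponding wave. It vanishes for $\pi-2/\lambda\le|\zeta|\le\pi$, and it equals $1$ for $|\zeta|\le\pi-3/\lambda$.
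\end{itemize}
When it is applied, each cutoff has gradient at most $\Lambda^2$.

By Lemma \ref{structure}, the velocity in a core is exactly
\[
A_q^cx+\Lambda^{-1}\alpha\,k^\perp\Psi'(\zeta),
\]
with the amplitude of the current wave. During a wave, a particle in the core keeps its phase $\zeta$. Its coordinates $y$ change by $\Lambda^{-1}d\,\hat m^\perp\Psi'(\zeta)$. By \eqref{zbound}, the total displacement in $y$ on $[t_q,1]$ is at most $\Lambda^{-1/2}$, which is much smaller than $\lambda^{-6}$.

Hence a particle in $\supp\Gamma$ stays in its core, and it lies in the plateau of the current wave. It follows that
\begin{equation}\label{good}
\nabla v_{q+1}=\mathsf A\qquad\text{on }\supp\Gamma(t)\cap\{0<x_1<\pi\},\quad t_q<t<t_{q+1}.
\end{equation}

At time $t_{q+1}$, tile the plane by translates of $\Sigma_{q+1}^{-1}Q$, where $Q$ is now the rectangle of generation $q+1$. As the new cells, take the tiles whose closures meet $\supp\Gamma(t_{q+1}^-)\cap\{0<x_1<\pi\}$.

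Their diameter is at most $4\Lambda^{-3}$. By the margins in the cutoffs, they lie in a core and in the plateau of the final wave, and they stay there until $t=1$. By Lemma \ref{next}, the flow on them is affine with state $(G_{q+1},b_{q+1})$, apart from the term $\theta'''$ and a function of $t$ in the temperature.

By (W2), $\theta'''$ lies in $\cN(\lambda_{q+1})$ and is independent of $x_1$ on each new cell. The center of a new cell moves according to
\[
X(t)+G_q^c(t)\Sigma_q^{-1}\big(y^0+\Lambda^{-1}d(t)\,\hat m^\perp\Psi'(\zeta^0)\big),
\]
where $X$ is the center of the old cell and $y^0,\zeta^0$ are constants. This curve lies in $\cP(N_{q+1})$. Thus $(H_{q+1})$ holds.

The asymptotic bounds in this induction do not accumulate. The waves depend only on the data of Section \ref{s4}. The new function $\vartheta$ is determined by the waves of the previous generation. The norms of the centers increase only by terms in $\cP(N_{q+1})$.

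\subsection{Conclusion}
Part (a) has been verified.

For part (b), Lemma \ref{prepare}, (W1) and (W2) show that the increments of $\psi_q$ and $\theta_q$ lie in $\cP(\lambda_{q+1})$. They also show that the increments of $v_q$ and $\theta_q$ are summable in $C([0,1];C^s)$ for every $s<1$. The difference $h_{q+1}-h_q$ is a sum of three terms. The first two come from Lemma \ref{prepare} and (W3), and lie in $\cN(\lambda_q)$. The third is
\[
(\partial_t+v_{q+1}\cdot\nabla)\theta''' ,
\]
which lies in $\cN(\lambda_{q+1})$. This proves (b).

It remains to prove (c). On $[t_q,t_{q+1}]$ we have $v=v_{q+1}$. By \eqref{good}, along any trajectory in $\supp\Gamma\cap\{0<x_1<\pi\}$, the gradient of a transported function solves $\dot\xi^*=-\mathsf A^T\xi^*$. Applied to $\Phi$, and combined with the symmetry in $x_1$, this gives \eqref{c2}. Lemma \ref{growth} gives \eqref{c3}.

The function $\Gamma$ is a product of transported cutoffs, of which at most $n$ are introduced in generation $q$. By Lemma \ref{growth}, each of these contributes at most
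\[
\lambda_{q+1}^2\lambda_{q+2}^{-1/4}|\xi|\le\lambda_{q+1}^{-1}|\xi|
\]
to $|\nabla\Gamma|$. Since $n\le(\log\lambda_{q-1})^{300}$, the sum of all contributions is at most $\delta_1|\xi|$.

Finally, for $q\ge1$ the support of $\Gamma(t_q^-)$ is covered by the closed cells of generation $q$ and their mirror images. So the cutoff at time $t_q$ changes $\Gamma$ on a set of measure at most $C\lambda_q^{-1/2}$. For $q=0$ we must add $C/\lambda_{-1}$. Each cutoff in the phase changes $\Gamma$ on a set of measure at most $C/\lambda_q$, because the sides of the cores are much longer than $1/\Lambda$. The sum of the $L^2$ norms of the jumps is therefore at most
\[
C\lambda_{-1}^{-1/2}+C\sum_{q\ge0}\Big(\lambda_q^{-1/4}+(\log\lambda_{q-1})^{300}\lambda_q^{-1/2}\Big).
\]
This is at most $\delta_1$ when $\lambda_{-1}$ is large. Thus \eqref{c1} holds, and Proposition \ref{main} is proved. \qed

\end{document}
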